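\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Gibbs dynamics on planar domains]{Invariant Gibbs dynamics for the cubic
Schr\"odinger equation on planar domains with rough boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a global flow for the defocusing Wick ordered cubic Schr\"odinger
equation on a bounded planar domain with Dirichlet boundary condition. The flow
is defined almost everywhere for the Gibbs measure and leaves this measure
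invariant. Every bounded simply connected domain and every bounded Lipschitz
domain is allowed, and no symmetry is imposed on the data. The spectral Galerkin
approximations converge to the flow at an explicit rate, and any solution whose
time marginals are dominated by the Gibbs measure coincides with it. Earlier
constructions for non-radial data on domains used compactness and gave no
uniqueness. We use neither Strichartz estimates nor a local well-posedness
theory. The truncation error is estimated in duality with the derivative of the
Galerkin flow, and this derivative is controlled by averaging over short time
intervals.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $\Omega\subset\R^2$ be a bounded domain and let $d(x)$ be the distance from
$x\in\Omega$ to $\partial\Omega$. Let $-\Delta$ be the Dirichlet Laplacian, with
form domain $H_0^1(\Omega)$, and let $(\varphi_n)$ be an orthonormal basis of
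real eigenfunctions with eigenvalues $(\lambda_n^2)$. Our only assumption on
$\Omega$ is that the Green function of $-\Delta$ satisfies
\begin{equation}\label{as:G}
 G(x,y)\le C_\Omega\log\Big(2+\frac{d(x)}{|x-y|}\Big),\quad x,y\in\Omega .
\end{equation}
This requires no smoothness of the boundary. We show in Section~\ref{sec5} that
it holds for all bounded simply connected domains and all bounded Lipschitz
domains.

Put $A=1-\Delta$ and $\omega_n=(1+\lambda_n^2)^{-1/2}$. For $s\in\R$, let
$\dot H^s$ be the space of series $u=\sum u_n\varphi_n$ with
$\|u\|_{\dot H^s}^2=\sum\omega_n^{-2s}|u_n|^2<\infty$. Let $\Pi_N$ be the
orthogonal projector onto $E_N=\operatorname{span}\{\varphi_n:\lambda_n\le N\}$.
The Gaussian free field $\mu$ is the law of $\sum\omega_ng_n\varphi_n$, where the
$g_n$ are independent standard complex Gaussian variables. It is carried by
$\dot H^{-s}$ for every $s>0$, but not by $L^2(\Omega)$, so the nonlinearity has
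to be renormalized. With $v=\Pi_Nu$ and
$\sigma_N=\sum_{\lambda_n\le N}\omega_n^2\varphi_n^2$ we set
\begin{equation*}
 F_N(u)=(|v|^2-2\sigma_N)v,\qquad
 V_N(u)=\frac12\int_\Omega\big(|v|^4-4\sigma_N|v|^2+2\sigma_N^2\big)\dd x,
\end{equation*}
and we let $\rho_N$ be the probability measure proportional to $e^{-V_N}\mu$. As
$N\to\infty$, $F_N$ converges to a limit $F={:}|u|^2u{:}$ and $\rho_N$ converges
to the Gibbs measure $\rho$, which is equivalent to $\mu$; see
Proposition~\ref{prop:Gibbs}. We are concerned with the equation
\begin{equation}\label{eq:NLS}
 i\partial_tu=Au+F(u),\quad t\in\R;\qquad u(0)=u_0,
\end{equation}
for $\rho$-typical $u_0$, and with its Galerkin approximation
\begin{equation}\label{eq:Gal}
 i\partial_tu=Au+\Pi_NF_N(u),\quad t\in\R;\qquad u(0)=u_0 .
\end{equation}
The flow $\Phi^N_t$ of \eqref{eq:Gal} is global and preserves $\rho_N$. The
problem is to decide whether $\Phi_t^N$ converges, and whether a solution of
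\eqref{eq:NLS} with law $\rho$ at all times is determined by its initial value.

On the square torus the invariant flow was constructed by Bourgain \cite{Bo}, and
for all odd powers by Deng, Nahmod and Yue \cite{DNY}. See \cite{FOSW} for
irrational tori and \cite{WYZZ} for weaker dispersion. These papers rely on
Fourier series and lattice point counting. Burq, Camps, Sun and Tzvetkov
\cite{BCST} treat smoother Gaussian data on the sphere by means of spherical
harmonics, and they announce the case of the Gibbs measure. On the disc,
invariant flows are known for radial data \cite{Tz,BB}, where no renormalization
is needed. For non-radial data on domains, Burq, Thomann and Tzvetkov \cite{BTT}
and Oh and Thomann \cite{OT} obtained solutions with law $\rho$ at all times.
Their compactness arguments yield neither uniqueness nor a flow. We know of no
planar domain for which uniqueness has been proved in this setting.

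Theorem~\ref{thm:main} solves the problem for every domain satisfying
\eqref{as:G}. It states that $\Phi^N_tu_0$ converges in probability in
$C([-T,T];\dot H^{-s})$ at the rate $\exp(-(\log N)^\gamma)$, where
$\gamma=\gamma(T)>0$, and almost surely along dyadic $N$. The limit is a group of
$\rho$-preserving maps that solves \eqref{eq:NLS}. Moreover, every random
solution whose time marginals are bounded by a multiple of $\rho$ is given by
this group. This is the uniqueness class of the DiPerna--Lions theory \cite{AF},
which was recently used for renormalized Hartree equations in \cite{NZZ}. It
contains the stationary solutions of \cite{OT}. Corollary~\ref{cor:main} gives
the convergence of time correlation functions. Our argument is restricted to the
cubic power and to the Dirichlet condition, and we do not expect the rate to be
optimal.

The proof has two parts. The Galerkin error is the time integral of the
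derivative of $\Phi^N$ applied to the residual $R=\Pi_N(F-F_N)$. We have no
useful bound for $R$ in $L^2(\Omega)$. However, each Fourier coefficient of the
error pairs $R$ with a gradient that depends only on the modes in $E_N$, and
Gaussian orthogonality shows that such a pairing gains almost a full power of
$N$ (Lemma~\ref{lem:dual}). Measuring an approximation error by duality with a
functional of the Gaussian input, rather than in norm, is the principle of the
weak error analysis in \cite{AKrL,AKoL}. That the residual has zero conditional
mean is familiar from optimal prediction \cite{CHK}, and the independence of high
and low frequencies is exploited in \cite{Br,DNY}.

It remains to show that the derivative of $\Phi^N_t$ is much smaller than $N$.
The energy method, combined with invariance as in \cite{BB} and with the
$L^p$ interpolation of Yudovich \cite{Yu}, gives only $\exp(Ct(\log N)^2)$. In
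the second part of the proof we improve this to $\exp(Ct\log N\log\log N)$. Near
a point $x$ we split the field at the frequency $(\log N)^{16}/d(x)$. By
\eqref{as:G} the lower part has variance $O(\log\log N)$. For the upper part,
finite propagation speed lets us replace $\Omega$ by the plane, where waves
disperse. The improved bound allows time steps of length $c/\log\log N$. The sum
of these steps over the levels $N,N^8,N^{64},\dots$ diverges, as in Osgood's
criterion, and this is enough to reach all times.

Section~\ref{sec2} contains the spectral and Gaussian estimates and the
construction of $\rho$. Section~\ref{sec3} is devoted to time averages of the
linear flow. In Section~\ref{sec4} we prove stability of the Galerkin flow, the
duality estimate, and the main theorem. Assumption \eqref{as:G} is verified in
Section~\ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Function spaces and kernels}
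We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner
product of $L^2(\Omega)$, and $\|\cdot\|_q$ for the norm of $L^q(\Omega)$.
Functions on $\Omega$ are extended by zero. Implicit constants may depend on
$\Omega$ and on fixed parameters, but not on truncation levels or on the scale
$\delta$ used below. The level $N$ is a sufficiently large real number, and
\begin{equation*}
 p=\log N,\qquad L=(\log N)^{16},\qquad \tau=1/L .
\end{equation*}

On any open set, the Dirichlet heat kernel satisfies
$0\le h_t(x,y)\le(4\pi t)^{-1}e^{-|x-y|^2/4t}$; see \cite{Da}. Hence
\begin{equation}\label{eq:Weyl}
 \sum_{\lambda_n\le\lambda}\varphi_n(x)^2\le e\,h_{\lambda^{-2}}(x,x)
 \lesssim\lambda^2 .
\end{equation}
It follows that $\dim E_N\lesssim N^2$ and $\|w\|_\infty\lesssim N\|w\|$ for
$w\in E_N$. Since $N^{1/p}=e$, H\"older's inequality and interpolation between
$L^2$ and $L^\infty$ give
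\begin{equation}\label{eq:Yud}
 \|fw\|\lesssim\|f\|_p\|w\|,\qquad
 \|f_1f_2w\|\lesssim\|f_1\|_p\|f_2\|_p\|w\|,\qquad w\in E_N .
\end{equation}
Assumption \eqref{as:G} enters only through the bound
\begin{equation}\label{eq:sigma}
\begin{split}
 \sigma_\lambda(x)&\le e\sum_n\lambda_n^{-2}e^{-\lambda_n^2/\lambda^2}\varphi_n(x)^2\\
 &=e\int_\Omega G(x,y)h_{\lambda^{-2}}(x,y)\dd y\lesssim\log(2+\lambda d(x)).
\end{split}
\end{equation}
In particular, $\sigma_N\lesssim\log N$. Let
$C_N(x,y)=\sum_{\lambda_n\le N}\omega_n^2\varphi_n(x)\varphi_n(y)$. Products and
powers of kernels are always taken pointwise.

\begin{lemma}\label{lem:kernel}
For $1\le k\le4$ and $N\le N'<\infty$, the kernels $C_{N'}^k-C_N^k$ and
$(C_{N'}-C_N)^k$ define nonnegative operators on $L^2(\Omega)$ of norm
$\lesssim N^{-2}(\log N)^{k-1}$.
\end{lemma}

\begin{proof}
Let $K_1$ be a nonnegative operator and $K_2(x,y)=\sum_jf_j(x)f_j(y)$ a finite
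sum with real $f_j$. Then
\[
 0\le\langle(K_1K_2)f,f\rangle=\sum_j\langle K_1(f_jf),f_jf\rangle
 \le\|K_1\|\sup_xK_2(x,x)\,\|f\|^2 .
\]
For $M\le M'\le2M$ we apply this with $K_1=C_{M'}-C_M$, whose norm is at most
$M^{-2}$, and $K_2=\sum_{i<k}C_{M'}^iC_M^{k-1-i}$. Thus $C_{M'}^k-C_M^k$ has norm
$\lesssim M^{-2}(\log M)^{k-1}$. Summation over $M=2^jN$ proves the first claim.
The second follows since, by the binomial formula,
$0\le(C_{N'}-C_N)^k\le C_{N'}^k-C_N^k$ as operators.
\end{proof}

\subsection{Gaussian chaos and the Gibbs measure}
A Hilbert space valued polynomial $X$ of degree $k$ in the $g_n$ satisfies
$\|X\|_{L^q(\mu)}\le(q-1)^{k/2}\|X\|_{L^2(\mu)}$ for $q\ge2$. For this
hypercontractive estimate and for Wick products we refer to \cite{Ja}. For
nonnegative random variables $X=X_N$ we write
\[
 X\prec a_N\quad\text{if}\quad
 \|X\|_{L^{c\log N}(\mu)}\le C_c\,a_N\ \text{ for every }c\ge1 .
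\]
When $X$ depends on further parameters, the constants are required to be uniform
in them. By the inequalities of H\"older and Minkowski, such bounds can be
multiplied, added and integrated.

The following lemma is the iterated noncommutative Khintchine inequality of
\cite{HP}. Estimates of this kind are used for dispersive equations in
\cite{DNY2}.

\begin{lemma}\label{lem:chaos}
Let $M(n,a;n',a')$ be complex numbers, where each index takes $O(N^2)$ values.
Let $\|M\|_\flat$ be the largest of the operator norms of the four matrices
obtained from $M$ by grouping the indices into rows and columns as
\[
 (n,a)\,|\,(n',a'),\qquad(n',a)\,|\,(n,a'),\qquad
 (n,n',a)\,|\,a',\qquad a\,|\,(n,n',a').
\]
Then the matrix with entries
$\sum_{n,n'}(g_n\bar g_{n'}-\E\,g_n\bar g_{n'})M(n,a;n',a')$ has operator norm
$\prec\|M\|_\flat\log N$.
\end{lemma}

\begin{proof}
Let $g'$ be an independent copy of $g$. By Jensen's inequality we may replace the
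centered product by $g_n\bar g_{n'}-g'_n\bar g'_{n'}$. This equals
$\xi_n\bar\eta_{n'}+\eta_n\bar\xi_{n'}$, where $\xi=(g+g')/\sqrt2$ and
$\eta=(g-g')/\sqrt2$ are independent standard Gaussian families. For $q\ge2$ and
matrices $B_n$, the noncommutative Khintchine inequality \cite[Section~9.8]{Pi}
bounds the $L^q$ norm of the Schatten norm $\|\sum\xi_nB_n\|_{S_q}$ by $C\sqrt q$
times the larger of the $S_q$ norms of the block row and the block column
$(B_n)$. We apply it first in $\xi$ and then in $\eta$. This gives $Cq$ times the
largest $S_q$ norm of the four matrices above. For $q=c\log N$ these norms are
comparable to the operator norms, because all dimensions are polynomial in $N$.
\end{proof}

We include the construction of $\rho$, since the boundary may be rough. The index
$N=\infty$ will refer to $V$, $F$, $\rho$, and $\Pi_\infty=I$.

\begin{proposition}\label{prop:Gibbs}
For $q<\infty$ the limits $V=\lim V_N$ and $F=\lim F_N$ exist in $L^q(\mu)$ and
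$L^q(\mu;\dot H^{-2})$, respectively, and both errors are $O(N^{-1/2})$. The
densities $\mathrm d\rho_N/\mathrm d\mu$ are bounded in $L^q(\mu)$, the measures
$\rho_N$ converge in total variation to $\rho\propto e^{-V}\mu$ with error
$O(N^{-1/2})$, and $\|\langle F_N,\varphi_n\rangle\|_{L^q(\mu)}\lesssim1$. For
$b>0$, $N\le N'\le\infty$ and all Borel sets $U$,
\begin{equation}\label{eq:compare}
 \rho_{N'}(U)\lesssim\rho_N(U)+N^{-b},\qquad
 \rho_N(U)\lesssim\rho_{N'}(U)+N^{-b}.
\end{equation}
\end{proposition}

\begin{proof}
For $N\le N'<\infty$, Wick's formula gives
\[
 \E|V_{N'}-V_N|^2=\iint(C_{N'}^4-C_N^4),\qquad
 \E|\langle F_{N'}-F_N,f\rangle|^2=2\langle(C_{N'}^3-C_N^3)f,f\rangle .
\]
The assertions on $V_N$ and $F_N$ follow from Lemma~\ref{lem:kernel},
hypercontractivity, and $\sum\omega_n^4<\infty$. In particular,
$\|V_{N'}-V_N\|_{L^q(\mu)}\le Cq^2N^{-1/2}$ with $C$ independent of $q$. We also
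have $V_N\ge-\int\sigma_N^2\ge-C(\log N)^2$. Nelson's argument
\cite[Chapter~V]{Si} uses only these two facts and gives
$\sup_N\|e^{-V_N}\|_{L^q(\mu)}<\infty$. Since $\E V_N=0$, the normalizing
constants lie between $1$ and $C$. The total variation bound follows from
$|e^{-V}-e^{-V_N}|\le|V-V_N|(e^{-V}+e^{-V_N})$. Finally, the densities of
$\rho_N$ and $\rho_{N'}$ are comparable on the set $\{|V_N-V_{N'}|\le1\}$, whose
complement has measure $O(N^{-b})$ for both. This proves \eqref{eq:compare}.
\end{proof}

Consequently, $X\prec a_N$ implies the same moment bounds under $\rho_N$. By
Markov's inequality, such bounds provide for every $b>0$ a constant $C$ with
\begin{equation}\label{eq:tail}
 \rho_N(X>Ca_N)\le N^{-b}.
\end{equation}

\begin{lemma}\label{lem:point}
It holds that $\|\Pi_Nu\|_p\prec\log N$ and, uniformly in $t\in\R$,
$\|e^{-itA}\Pi_NF_N(u)\|_p\prec(\log N)^3$.
\end{lemma}

\begin{proof}
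By Minkowski's inequality and hypercontractivity it suffices to show that the
values of these fields at a fixed point $x$ have variances $O(\log N)$ and
$O((\log N)^3)$, respectively. The first variance is $\sigma_N(x)$. The value of
the second field is $\langle F_N,f\rangle$ for an $f\in E_N$ with
$\|f\|_{\dot H^{-1}}^2=\sigma_N(x)$. Put $\varepsilon_n=\omega_n\varphi_n$ and
$k=A^{-1}f$. The functions $\varepsilon_n$ belong to $H_0^1\cap L^\infty$, and so
do their products. Therefore, with sums over the modes in $E_N$,
\[
 \E|\langle F_N,f\rangle|^2=2\sum_{n_1,n_2,n_3}
 \big|\langle\varepsilon_{n_1}\varepsilon_{n_2}\varepsilon_{n_3},k\rangle
 +\langle\nabla(\varepsilon_{n_1}\varepsilon_{n_2}\varepsilon_{n_3}),\nabla k\rangle\big|^2 .
\]
Both $(\varepsilon_n)$ and $(\nabla\varepsilon_n)$ are orthogonal families with
norms at most $1$. After using the product rule, we apply Bessel's inequality in
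one index, which is the differentiated one in the gradient terms. Summation over
the two other indices produces $\sigma_N^2$. The result is
$\lesssim(\log N)^2(\|k\|^2+\|\nabla k\|^2)=(\log N)^2\|f\|_{\dot H^{-1}}^2$.
\end{proof}

\section{Time averages of the linear flow}\label{sec3}

Let $\cH=L^2([0,\tau]\times\R^2;\tau^{-1}\mathrm dt\,\mathrm dx)$. For $v\in E_N$
we define
\begin{equation*}
 \Lambda(v)=\sup_{w\in E_N,\ \|w\|\le1}\big\|(e^{-itA}v)(e^{-itA}w)\big\|_{\cH}^2 .
\end{equation*}
Inequality \eqref{eq:Yud} gives $\Lambda(\Pi_Nu)\prec(\log N)^2$. In this section
we remove almost one logarithm. We start with an estimate for products of
eigenfunctions away from the boundary. Its proof uses finite propagation speed in
the manner of \cite{CGT}.

\begin{lemma}\label{lem:window}
Let $\delta>0$, let $j,l\ge0$ be integers, and put $m=1+\min(j,l)$. If
$f\in L^2(\Omega)$ vanishes outside $\{d>\delta\}$, then
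\[
 \sum_{\substack{\lfloor\delta\lambda_n\rfloor=j\\ \lfloor\delta\lambda_a\rfloor=l}}
 |\langle f,\varphi_n\varphi_a\rangle|^2\lesssim\delta^{-2}\int_{\R^2}|\hat f(\xi)|^2
 \Big(\frac m{(1+\delta|\xi|+|j-l|)^{1/2}}+m^{1/2}\Big)\dd\xi .
\]
\end{lemma}

\begin{proof}
Choose an even Schwartz function $\eta\ge0$ with $\eta\ge1$ on $[-1,1]$ and with
$\hat\eta$ supported in $[-1,1]$. Put $\eta_j(s)=\eta(s-j)+\eta(s+j)$, and let
$K_j$ be the kernel of $\eta_j(\delta\sqrt{-\Delta})$. The sum in the lemma is at
most
\[
 \sum_{n,a}\eta_j(\delta\lambda_n)\eta_l(\delta\lambda_a)|\langle f,\varphi_n\varphi_a\rangle|^2
 =\iint f(x)\overline{f(y)}K_j(x,y)K_l(x,y)\dd x\dd y .
\]
The operator $\eta_j(\delta\sqrt{-\Delta})$ is a superposition of the operators
$\cos(t\sqrt{-\Delta})$ with $|t|\le\delta$. During this time a free wave with
data in $C_c^\infty(\{d>\delta\})$ remains compactly supported in $\Omega$. By
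uniqueness it is also the Dirichlet wave. Hence on $\{d>\delta\}^2$ the kernel
$K_j$ agrees with the kernel of the Fourier multiplier $\eta_j(\delta|\xi|)$ on
$\R^2$. The double integral is therefore a constant multiple of
\[
 \delta^{-2}\int_{\R^2}|\hat f(\xi)|^2
 \big(\eta_j(|\cdot|)*\eta_l(|\cdot|)\big)(\delta\xi)\dd\xi .
\]

Let $\alpha_{jl}$ be the convolution of the indicator functions of the annuli
$\{j\le|\xi|<j+1\}$ and $\{l\le|\xi|<l+1\}$. We claim that
\begin{equation}\label{eq:annuli}
 \alpha_{jl}(\xi)\lesssim m(1+|\xi|+|j-l|)^{-1/2}+m^{1/2}.
\end{equation}
Assume that $j\le l$. Clearly $\alpha_{jl}\lesssim m$, and $\alpha_{jl}(\xi)=0$
unless $|\xi|\ge l-m$. Consider the points $\xi'$ of the circle $|\xi'|=r$ with
$l\le|\xi-\xi'|<l+1$. The cosine of their angle with $\xi$ lies in an interval of
length at most $(l+1)/(r|\xi|)$, so the angles form a set of measure
$\lesssim((l+1)/(r|\xi|))^{1/2}$. Integration over $r\in[j,j+1)$ gives
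$\alpha_{jl}(\xi)\lesssim(m(l+1)/|\xi|)^{1/2}$. If $l>2m$, then $|\xi|\gtrsim l$
on the support and $\alpha_{jl}\lesssim m^{1/2}$. If $l\le2m$, then
$\alpha_{jl}\lesssim m(1+|\xi|)^{-1/2}$, and $|j-l|\le1+|\xi|$ on the support.
This proves \eqref{eq:annuli}.

For $s\ge0$ we have $\eta_j(s)\lesssim(1+|s-j|)^{-10}$. When $(j,l)$ is replaced
by $(j',l')$, the right-hand side of \eqref{eq:annuli} grows at most by the factor
$(1+|j-j'|+|l-l'|)^{3/2}$. Summing over $j',l'$, we find that
$\eta_j(|\cdot|)*\eta_l(|\cdot|)$ also satisfies \eqref{eq:annuli}.
\end{proof}

Next we bring in the time variable. We write $e_n(t)=e^{-itA}\varphi_n$ and
$\cN_\delta=\{n:L/\delta<\lambda_n\le N\}$. The indices $a,a'$ range over the
modes in $E_N$.

\begin{lemma}\label{lem:collapse}
Let $0<\delta\le\operatorname{diam}\Omega$, and let $f\in\cH$ vanish outside
$[0,\tau]\times\{d>\delta\}$. Then
\begin{align}
 \sum_{n\in\cN_\delta}\sum_a|\langle f,\omega_ne_ne_a\rangle_{\cH}|^2
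 &\lesssim L^{-1/2}\log N\,\|f\|_{\cH}^2,\label{eq:plus}\\
 \sum_{n\in\cN_\delta}\sum_a|\langle f,\omega_ne_n\bar e_a\rangle_{\cH}|^2
 &\lesssim\log N\,\big\|(1+\delta|\nabla|)^{-1/4}f\big\|_{\cH}^2
 +L^{-1/2}\|f\|_{\cH}^2,\label{eq:minus}
\end{align}
where $|\nabla|$ is the Fourier multiplier $|\xi|$ on $\R^2$.
\end{lemma}

\begin{proof}
Put $f_\nu=\tau^{-1}\int_0^\tau e^{it\nu}f(t)\dd t$ and
$\nu_{na}=(1+\lambda_n^2)\pm(1+\lambda_a^2)$, with the upper sign for
\eqref{eq:plus}. The terms of the sums are
$\omega_n^2|\langle f_{\nu_{na}},\varphi_n\varphi_a\rangle|^2$. We apply the
Sobolev inequality
\[
 |k(\nu_0)|^2\lesssim\tau\int_{|\nu-\nu_0|\le L}\big(|k(\nu)|^2+\tau^{-2}|k'(\nu)|^2\big)\dd\nu
\]
to $k(\nu)=\langle f_\nu,\varphi_n\varphi_a\rangle$. Note that $k'/\tau$ is
obtained by replacing $f$ with $i(t/\tau)f$. By Plancherel's theorem in $t$, it
is then enough to prove, for fixed $\nu$ and for $f=f(x)$ vanishing outside
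$\{d>\delta\}$, that
\begin{equation}\label{eq:fixednu}
 \sum_{\substack{n\in\cN_\delta,\ a\\|\nu_{na}-\nu|\le L}}
 \omega_n^2|\langle f,\varphi_n\varphi_a\rangle|^2
 \lesssim\int_{\R^2}|\hat f(\xi)|^2\theta_\pm(\delta\xi)\dd\xi,
\end{equation}
where $\theta_+=L^{-1/2}\log N$ and
$\theta_-(\xi)=(1+|\xi|)^{-1/2}\log N+L^{-1/2}$.

Let $\mathcal P$ be the set of pairs
$(j,l)=(\lfloor\delta\lambda_n\rfloor,\lfloor\delta\lambda_a\rfloor)$ that occur
in \eqref{eq:fixednu}. They satisfy $L/2\le j\lesssim N$ and $l\lesssim N$. Since
$\delta^2L\lesssim j$, they also satisfy $|j^2\pm l^2-\nu'|\lesssim j+l$, with
$\nu'$ independent of the pair. Hence each value of $m=1+\min(j,l)$ is taken by
$O(1)$ pairs in $\mathcal P$. For the upper sign, the same is true of each value
of $|j-l|$. Moreover, $\omega_n^2\le\delta^2j^{-2}\lesssim\delta^2\max(m,L)^{-2}$.
By Lemma~\ref{lem:window}, \eqref{eq:fixednu} holds with $\theta_\pm(\xi)$
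replaced by
\[
 \sum_{(j,l)\in\mathcal P}\frac1{\max(m,L)^2}
 \Big(\frac m{(1+|\xi|+|j-l|)^{1/2}}+m^{1/2}\Big).
\]
The terms with $m^{1/2}$ add up to $O(L^{-1/2})$. The remaining terms add up to
$O((1+|\xi|)^{-1/2}\log N)$, which settles the lower sign. For the upper sign,
the Cauchy--Schwarz inequality bounds their sum by
\[
 \Big(\sum_{\mathcal P}\max(m,L)^{-2}\Big)^{1/2}
 \Big(\sum_{\mathcal P}(1+|j-l|)^{-1}\Big)^{1/2}\lesssim L^{-1/2}(\log N)^{1/2}.\qedhere
\]
\end{proof}

The two estimates show that the only large contribution comes from the low
frequencies of the products $e_n\bar e_a$. We bound this contribution directly
and treat the rest by Lemma~\ref{lem:chaos}.

\begin{proposition}\label{prop:Lambda}
It holds that $\Lambda(\Pi_Nu)\prec\log N\log\log N$.
\end{proposition}

\begin{proof}
Write $z(t)=e^{-itA}\Pi_Nu$ and $w(t)=\sum_aw_ae_a(t)$, where $\sum|w_a|^2\le1$.
For $\delta\in2^{\mathbf Z}$ we consider the layers
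\[
 \Gamma_\delta=\{2\delta<d\le4\delta\},\qquad\Gamma_\delta^+=\{\delta<d\le5\delta\}.
\]
The nonempty $\Gamma_\delta$ partition $\Omega$, and the $\Gamma_\delta^+$ have
bounded overlap. Let $\zeta_\delta=\sum_{n\in\cN_\delta}\omega_ng_ne_n$. It
vanishes for all but $O(\log N)$ nonempty layers. Fix a smooth even probability
density $s$ supported in the unit disc. Put $\kappa=L^{1/2}$, and let $S_\delta$
be convolution with $(\kappa/\delta)^2s(\kappa x/\delta)$. We define
\[
 y=\sum_\delta1_{\Gamma_\delta}(z-\zeta_\delta),\qquad
 Z=\sum_\delta1_{\Gamma_\delta}S_\delta|\zeta_\delta|^2,\qquad
 W=\sum_\delta1_{\Gamma_\delta}S_\delta|w|^2 .
\]
Since $|S_\delta(\zeta_\delta\bar w)|^2\le(S_\delta|\zeta_\delta|^2)(S_\delta|w|^2)$,
we have
\begin{equation}\label{eq:split}
 \|zw\|_{\cH}^2\lesssim\|yw\|_{\cH}^2+\frac1\tau\int_0^\tau\!\!\int_\Omega ZW\dd x\dd t
 +\sum_\delta\big\|1_{\Gamma_\delta}(1-S_\delta)(\zeta_\delta\bar w)\big\|_{\cH}^2 .
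\end{equation}

For $x\in\Gamma_\delta$ the Gaussian variable $y(t,x)$ has variance at most
$\sigma_{L/\delta}(x)$, which is $O(\log L)$ by \eqref{eq:sigma}. Thus
$\|y(t)\|_p^2\prec\log N\log L$. By \eqref{eq:Yud}, the supremum over $w$ of the
first term in \eqref{eq:split} is $\prec\log N\log\log N$.

For the second term, note that $\|W(t)\|_1\lesssim1$ and
$\|W(t)\|_\infty\lesssim N^2$, so that $\int ZW\dd x\lesssim\|Z(t)\|_p$. At a
fixed point, $Z$ is a nonnegative quadratic form in $(g_n)$. Its trace is
$O(\log N)$ and its norm is $O((\kappa/\delta)^2(\delta/L)^2)=O(1/L)$.
Diagonalizing the form, we obtain $\E e^{Z(t,x)}\le N^C$. Hence
$Z(t,x)\prec\log N$ and $\|Z(t)\|_p\prec\log N$.

For the third term we fix $\delta$ and omit it from the notation. Put
\[
 Y_{na}=1_\Gamma(1-S)(\omega_ne_n\bar e_a),\qquad
 M(n,a;n',a')=\langle Y_{na},Y_{n'a'}\rangle_{\cH},\qquad n,n'\in\cN .
\]
Then $\|1_\Gamma(1-S)(\zeta\bar w)\|_{\cH}^2=\sum g_n\bar g_{n'}\bar w_aw_{a'}M(n,a;n',a')$.
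For fixed $w$, the expectation of this expression is
\begin{equation}\label{eq:mean}
 \sum_n\Big\|\sum_a\bar w_aY_{na}\Big\|_{\cH}^2
 \le4\sum_n\|1_{\Gamma^+}\omega_ne_n\bar w\|_{\cH}^2
 \lesssim\log N\,\|1_{\Gamma^+}w\|_{\cH}^2 .
\end{equation}
The sum of these expectations over all layers is $O(\log N)$. We claim that
\begin{equation}\label{eq:flat}
 \|M\|_\flat\lesssim L^{-1/8}\log N=(\log N)^{-1}.
\end{equation}
Given \eqref{eq:flat}, Lemma~\ref{lem:chaos} shows that the supremum over $w$ of
the centered part is $\prec1$ for each layer. As there are $O(\log N)$ layers,
the proposition follows.

To prove \eqref{eq:flat}, consider the operator
$\mathcal Y\colon c\mapsto\sum c_{na}Y_{na}$ from $\ell^2$ to $\cH$. Its adjoint
maps $f$ to the coefficients
$\langle(1-S)1_\Gamma f,\omega_ne_n\bar e_a\rangle_{\cH}$, and $(1-S)1_\Gamma f$
vanishes outside $\{d>\delta\}$. Since
$|1-\hat s(\delta\xi/\kappa)|(1+\delta|\xi|)^{-1/4}\lesssim\kappa^{-1/4}$,
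estimate \eqref{eq:minus} yields
\[
 \|\mathcal Y\|^2\lesssim\kappa^{-1/2}\log N+L^{-1/2}\lesssim L^{-1/4}\log N .
\]
The matrix $(n,a)\,|\,(n',a')$ is the Gram matrix of $(Y_{na})$, so its norm is
$\|\mathcal Y\|^2$. For the matrix $(n,n',a)\,|\,a'$ and unit vectors $c,c'$, the
Cauchy--Schwarz inequality in $n'$ and \eqref{eq:mean} give
\[
 \Big|\sum_{n'}\Big\langle\sum_{n,a}c_{nn'a}Y_{na},\sum_{a'}c'_{a'}Y_{n'a'}\Big\rangle_{\cH}\Big|
 \lesssim\|\mathcal Y\|(\log N)^{1/2}\lesssim L^{-1/8}\log N .
\]
The matrix $a\,|\,(n,n',a')$ is symmetric to this one.

There remains the matrix $(n',a)\,|\,(n,a')$. We write
$(1-S)1_\Gamma(1-S)=1_\Gamma+K$, where $K$ has a kernel bounded by
$C(\kappa/\delta)^2$. The contribution of $1_\Gamma$ to $M$ is
\[
 \langle1_\Gamma\omega_ne_ne_{a'},1_\Gamma\omega_{n'}e_{n'}e_a\rangle_{\cH}.
\]
This is again a Gram matrix, and its norm is $O(L^{-1/2}\log N)$ by
\eqref{eq:plus}. The contribution of $K$, tested against unit vectors $c,c'$, is
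the time average of
\[
 \iint K(x',x)\Big(\sum_{n',a}c_{n'a}\omega_{n'}\bar e_{n'}(x')\bar e_a(x)\Big)
 \Big(\sum_{n,a'}c'_{na'}\omega_ne_n(x)e_{a'}(x')\Big)\dd x\dd x' .
\]
By orthogonality each bracket has norm at most $\delta/L$ in $L^2(\Omega^2)$.
This contribution is therefore $O(\kappa^2/L^2)=O(1/L)$, and \eqref{eq:flat} is
proved.
\end{proof}

\section{Convergence and uniqueness}\label{sec4}

We now compare the Galerkin flow at level $N$ with a solution at any higher
level, finite or infinite. In this way convergence and uniqueness follow from one
estimate.

\subsection{Approximation}
Equation \eqref{eq:Gal} is linear on the modes outside $E_N$. On $E_N$ it is the
Hamiltonian system with energy $\langle Av,v\rangle+V_N(v)$, and it conserves
$\|v\|$. Hence $\Phi_t^N$ is defined for all $t$, commutes with $\Pi_N$, and
preserves $\rho_N$ by Liouville's theorem. We denote by $D\Phi^N_t(v)$ the real
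linear derivative of the restriction of $\Phi_t^N$ to $E_N$. Complex conjugation
reverses time and preserves $\rho_N$, so it suffices to consider $t\ge0$.

Let $N\le\infty$ and $B\ge1$. A process $(u(t))_{t\in[0,T]}$ on an arbitrary
probability space, with continuous paths in $\dot H^{-1}$, is called
\emph{$B$-admissible of level $N$} if the law of $u(t)$ is at most $B\rho_N$ for
every $t$ and if, almost surely,
\begin{equation}\label{eq:sol}
 \langle u(t)-u(0),\varphi_n\rangle
 =-i\int_0^t\langle Au(r)+\Pi_NF_N(u(r)),\varphi_n\rangle\dd r
\end{equation}
for all $n$ and $t$. For $N=\infty$ this is our notion of solution of
\eqref{eq:NLS}. It implies the equation in the sense of distributions. For finite
$N$, the process $\Phi_t^Nu_0$ is $1$-admissible under $\rho_N$.

\begin{lemma}\label{lem:Holder}
For $s>0$ there is $\alpha>0$ such that, for all $T$ and $q$, the norm of
$t\mapsto\Phi_t^Nu_0$ in $C^\alpha([0,T];\dot H^{-s})$ is bounded in
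$L^q(\rho_N)$, uniformly in $N$.
\end{lemma}

\begin{proof}
We may assume that $s\le1$. By invariance and Proposition~\ref{prop:Gibbs}, all
moments of $\|\Phi_t^Nu_0\|_{\dot H^{-s/2}}$ and of
$\|\partial_t\Phi_t^Nu_0\|_{\dot H^{-3}}$ are bounded uniformly in $t$ and $N$.
Interpolation bounds the increments in $L^q(\rho_N;\dot H^{-s})$ by
$C|t-t'|^{s/(6-s)}$, and Kolmogorov's criterion applies.
\end{proof}

\subsection{Stability}
For $\cG\subset E_N$ we let $\cG^+$ denote the closed $N^{-2}$-neighborhood of
$\cG$ in $(E_N,\|\cdot\|)$.

\begin{proposition}\label{prop:stable}
There are $c_0>0$ and closed sets $\cG_N\subset E_N$ such that, for large $N$,
$\rho_N(\Pi_Nu\notin\cG_N)\le N^{-11}$ and
\[
 \|D\Phi_t^N(v)\|\le N^{1/4},\qquad v\in\cG_N^+,\quad
 0\le t\le t_N:=\frac{c_0}{\log\log N}.
\]
\end{proposition}

\begin{proof}
Put $\ell=\log N\log\log N$. For $v_0\in E_N$ let $u(t)=\Phi_t^Nv_0$. On each
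interval $I=[r,r+\tau]$ with $r\in\tau\mathbf Z\cap[0,1]$ let
$z(t)=e^{-i(t-r)A}u(r)$. We define $\cG_N$ as the set of those $v_0$ for which,
on all these intervals,
\begin{equation}\label{eq:good}
 \Lambda(u(r))\le C_1\ell,\qquad
 \int_I\|u\|_p^2\dd t\le C_1\tau(\log N)^2,\qquad
 \int_I\|u-z\|_p^2\dd t\le C_1\tau .
\end{equation}
Under $\rho_N$ the law of $u(t)$ does not depend on $t$. The moments of order
$\log N$ of the first two quantities are thus controlled by
Proposition~\ref{prop:Lambda} and Lemma~\ref{lem:point}. For the third we use
\[
 \|u(t)-z(t)\|_p\le\int_r^t\big\|e^{-i(t-t')A}\Pi_NF_N(u(t'))\big\|_p\dd t' ,
\]
so that Lemma~\ref{lem:point} gives the moment bound
$C\tau^3(\log N)^6\le C\tau$. By Markov's inequality as in \eqref{eq:tail} and a
union bound over $O(L)$ intervals, $\cG_N$ has the required measure if $C_1$ is
large.

Let $v_0\in\cG_N$, and let $\tilde u$ be a solution of \eqref{eq:Gal} in $E_N$
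with $\|\tilde u-u\|\le1/N$ up to some time $t^*\le1$. Then
$\|\tilde u-u\|_p\lesssim1$. Up to time $t^*$, the last two bounds in
\eqref{eq:good} therefore hold with $\tilde u$ in place of $u$, with the same $z$
and a larger constant. The linearization of \eqref{eq:Gal} at $\tilde u$ is
\[
 i\partial_tw=Aw+\Pi_N\big(2(|\tilde u|^2-\sigma_N)w+\tilde u^2\bar w\big).
\]
On $I\cap[0,t^*]$ let $w_0(t)=e^{-i(t-r)A}w(r)$, and put
$\beta=\tau(\log N)^2\le1$. By \eqref{eq:Yud} and Gronwall's lemma,
$\|w(t)-w_0(t)\|\lesssim\beta\|w(r)\|$. The real potential does not change
$\|w\|$. Using \eqref{eq:Yud} again, we get
\begin{align*}
 \|w(t)\|^2-\|w(r)\|^2&\le2\int_r^t\|\tilde uw\|^2\dd t'\\
 &\lesssim\int_r^t\big(\|zw_0\|^2+\|(\tilde u-z)w_0\|^2+\|\tilde u(w-w_0)\|^2\big)\dd t'\\
 &\lesssim(\tau\ell+\tau+\beta^3)\|w(r)\|^2\lesssim\tau\ell\,\|w(r)\|^2 .
\end{align*}
Iteration over the intervals gives $\|w(t)\|\le e^{C(t+\tau)\ell}\|w(0)\|$ for
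$t\le t^*$. If $c_0$ is small and $N$ is large, the factor is at most $N^{1/4}$
for $t\le\min(t^*,t_N)$.

Finally, let $t^*\le t_N$ be the largest time up to which all solutions starting
in the closed ball of radius $N^{-2}$ around $v_0$ stay within $1/N$ of $u$. Up
to this time the derivative of the flow is bounded by $N^{1/4}$ on the ball, so
these solutions in fact stay within $N^{-7/4}$ of $u$. By continuity $t^*=t_N$.
\end{proof}

\subsection{Duality and convergence}
For $N\le N'\le\infty$ we define the residual
\[
 R(u)=\Pi_N\big(F_{N'}(u)-F_N(u)\big).
\]
The next lemma estimates it in duality with functionals of the low modes.

\begin{lemma}\label{lem:dual}
For every Borel map $\psi\colon E_N\to E_N$ with $\|\psi\|\le1$,
\[
 \big\|\langle R(u),\psi(\Pi_Nu)\rangle\big\|_{L^2(\mu)}\lesssim N^{-1}(\log N)^3 .
\]
\end{lemma}

\begin{proof}
By Fatou's lemma we may assume that $N'<\infty$. Under $\mu$ the fields
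$v=\Pi_Nu$ and $\zeta=(\Pi_{N'}-\Pi_N)u$ are independent. With
$\sigma=\sigma_{N'}-\sigma_N$ we have
\[
 F_{N'}-F_N=2(|v|^2-\sigma_N)\zeta+v^2\bar\zeta+2v(|\zeta|^2-\sigma)
 +\bar v\zeta^2+(|\zeta|^2-2\sigma)\zeta .
\]
Each term is the product of a coefficient $a(v)$ and a Wick monomial in $\zeta$
of degree $k\in\{1,2,3\}$. The covariance kernel of this monomial is
$(C_{N'}-C_N)^k$, up to a factor at most $2$. We condition on $v$, which fixes
$\psi$. By Lemma~\ref{lem:kernel} and \eqref{eq:Yud}, the conditional second
moment of the pairing of such a term with $\psi$ is
\[
 \lesssim N^{-2}(\log N)^2\|a(v)\bar\psi\|^2
 \lesssim N^{-2}(\log N)^2\big(\|v\|_p^2+\log N\big)^2 .
\]
We take expectations and use Lemma~\ref{lem:point}.
\end{proof}

From here on constants may also depend on $B$ and $T$.

\begin{lemma}\label{lem:step}
Let $u$ be $B$-admissible of level $N'\ge N$ on $[0,t]$, where $t\le t_N$. For
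$1\le K\le N$,
\[
 \Prob\Big(\big\|\Pi_K\big(u(t)-\Phi_t^Nu(0)\big)\big\|>KN^{-1/2}\Big)\lesssim N^{-1/5}.
\]
\end{lemma}

\begin{proof}
The path $v(r)=\Pi_Nu(r)$ is absolutely continuous and satisfies
$i\partial_rv=Av+\Pi_NF_N(v)+R(u)$. Differentiating $\Phi^N_{t-r}v(r)$ in $r$, we
obtain
\begin{equation}\label{eq:error}
 v(t)-\Phi_t^Nv(0)=\int_0^tD\Phi^N_{t-r}(v(r))\big(-iR(u(r))\big)\dd r .
\end{equation}

We first show that $v$ stays in $\cG_N^+$, except on an event of probability
$O(1/N)$. Proposition~\ref{prop:Gibbs} gives $\E\|\partial_rv(r)\|^2\lesssim N^5$.
Outside an event of probability $O(1/N)$ we thus have
$\int_0^t\|\partial_rv\|^2\dd r\le N^6$, and then $\|v(r)-v(r')\|\le N^{-2}$ for
$|r-r'|\le N^{-10}$. By \eqref{eq:compare} and Proposition~\ref{prop:stable},
$\Prob(v(r)\notin\cG_N)\lesssim N^{-11}$ for each $r$. A union bound over
$r\in N^{-10}\mathbf Z\cap[0,t]$ proves the claim.

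Now define, as a function of $u\in\dot H^{-1}$,
\[
 X_r(u)=1_{\cG_N^+}(\Pi_Nu)\,\Pi_KD\Phi_{t-r}^N(\Pi_Nu)\big(-iR(u)\big).
\]
Let $f$ be one of the $O(K^2)$ vectors $\varphi_n,i\varphi_n$ with
$\lambda_n\le K$. Then
\[
 \operatorname{Re}\langle X_r(u),f\rangle=\operatorname{Re}\langle-iR(u),\psi(\Pi_Nu)\rangle,
 \qquad\psi(v)=1_{\cG_N^+}(v)\,D\Phi^N_{t-r}(v)^*f,
\]
where the adjoint refers to $\operatorname{Re}\langle\cdot,\cdot\rangle$. We have
$\|\psi\|\le N^{1/4}$ by Proposition~\ref{prop:stable}. The law of $u(r)$ has a
density bounded in $L^2(\mu)$, so Lemma~\ref{lem:dual} yields
\[
 \E\|X_r(u(r))\|\lesssim\|X_r\|_{L^2(\mu;L^2(\Omega))}\lesssim KN^{-3/4}(\log N)^3 .
\]
When $v$ stays in $\cG_N^+$, the projection by $\Pi_K$ of \eqref{eq:error} equals
$\int_0^tX_r(u(r))\dd r$. Markov's inequality completes the proof.
\end{proof}

To reach an arbitrary time we use the lemma on consecutive intervals, and we
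lower the truncation level from each interval to the next.

\begin{proposition}\label{prop:iterate}
For $T>0$ there is $\gamma_0>0$ with the following property. Let $N$ be large,
$K=\exp((\log N)^{\gamma_0})$ and $t\in[0,T]$. Then there is a continuous map
$\Psi\colon\dot H^{-1}\to E_K$, depending only on $N$, $T$ and $t$, such that
every $B$-admissible process on $[0,t]$ of level $N'\ge N$ satisfies
\[
 \Prob\big(\|\Pi_Ku(t)-\Psi(u(0))\|>K^{-2}\big)\lesssim K^{-1}.
\]
\end{proposition}

\begin{proof}
Let $K_j=K^{8^j}$ and $\ell_0=\log\log K$, so that
$t_{K_j}=c_0/(\ell_0+j\log8)$. The series $\sum_jt_{K_j}$ diverges. Let $J$ be
the first index with $\sum_{j=1}^Jt_{K_j}\ge T$. Comparison with an integral
gives
\[
 T>\sum_{j=1}^{J-1}t_{K_j}\ge\frac{c_0}{\log8}\log\frac{\ell_0+J\log8}{\ell_0+\log8}.
\]
For large $K$ it follows that $\log\log K_J\le2\cdot8^{T/c_0}\ell_0$. The choice
$\gamma_0=\frac128^{-T/c_0}$ thus ensures that $K_J\le N$.

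Write $t=s_1+\dots+s_J$ with $0\le s_j\le t_{K_j}$, and put
$r_j=t-s_1-\dots-s_j$, so that $r_0=t$ and $r_J=0$. We define $\Psi(u(0))=a_0$,
where
\[
 a_J=\Pi_{K_J}u(0),\qquad a_{j-1}=\Pi_{K_{j-1}}\Phi^{K_j}_{s_j}a_j,\quad j=J,\dots,1 .
\]
Let $v_j=\Pi_{K_j}u(r_j)$. We apply Lemma~\ref{lem:step} at level $K_j$ to the
process $u(r_j+\cdot)$, together with Proposition~\ref{prop:stable} and
\eqref{eq:compare}. Outside an event of probability
$\lesssim\sum_{j\ge1}K_j^{-1/5}\lesssim K^{-1}$, we have for all $1\le j\le J$
\[
 v_j\in\cG_{K_j},\qquad
 \big\|v_{j-1}-\Pi_{K_{j-1}}\Phi^{K_j}_{s_j}v_j\big\|\le K_{j-1}K_j^{-1/2}=K_{j-1}^{-3}.
\]
We then show by downward induction that $\|a_j-v_j\|\le K_j^{-2}$. This is
trivial for $j=J$. If it holds for $j$, then the segment from $v_j$ to $a_j$ lies
in $\cG_{K_j}^+$, and Proposition~\ref{prop:stable} gives
\[
 \|a_{j-1}-v_{j-1}\|\le K_j^{1/4}K_j^{-2}+K_{j-1}^{-3}\le K_{j-1}^{-2}.
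\]
The case $j=0$ is the assertion.
\end{proof}

We are ready for the main theorem.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded domain satisfying \eqref{as:G}. There is a
measurable map $u_0\mapsto(\Phi_tu_0)_{t\in\R}\in\bigcap_{s>0}C(\R;\dot H^{-s})$,
defined for $\rho$-almost every $u_0$, with the following properties.
\begin{enumerate}
\item[(i)] For $T>0$ there is $\gamma>0$ such that, with
$\epsilon_N=\exp(-(\log N)^\gamma)$, for every $s>0$ and all sufficiently large
$N$,
\[
 \rho\Big(\sup_{|t|\le T}\|\Phi_t^Nu_0-\Phi_tu_0\|_{\dot H^{-s}}>\epsilon_N\Big)\le\epsilon_N .
\]
Along $N=2^j$ the convergence holds $\rho$-almost everywhere.
\item[(ii)] For $\rho$-almost every $u_0$, the path $\Phi_tu_0$ solves
\eqref{eq:NLS}. Each $\Phi_t$ preserves $\rho$, and for all $t,t'\in\R$ it holds
that $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ $\rho$-almost everywhere.
\item[(iii)] If $u$ is $B$-admissible of level $\infty$ on $[0,T]$ for some $B$,
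then almost surely $u(t)=\Phi_tu(0)$ for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $u_N(t)=\Phi_t^Nu_0$. Let $N\le N'<\infty$, and let $K$ be as in
Proposition~\ref{prop:iterate}. We apply that proposition to $u_N$ under $\rho_N$
and to $u_{N'}$ under $\rho_{N'}$, with the same map $\Psi$. The exceptional sets
are transferred to $\rho$ by \eqref{eq:compare}. Outside a set of $\rho$-measure
$O(K^{-1/2})$ we obtain
\[
 \|\Pi_K(u_N(t)-u_{N'}(t))\|\le2K^{-2},\qquad t\in K^{-1/2}\mathbf Z\cap[0,T].
\]
Let $\alpha$ be the exponent of Lemma~\ref{lem:Holder} for $\dot H^{-s/2}$, and
put $\theta=\min(\alpha,s,1)/8$. By that lemma and \eqref{eq:compare}, both paths
have norm at most $K^\theta$ in $C^\alpha([0,T];\dot H^{-s/2})$, outside a set of
$\rho$-measure $O(K^{-1})$. Off these two sets,
\[
 \sup_{t\in[0,T]}\|u_N(t)-u_{N'}(t)\|_{\dot H^{-s}}
 \lesssim K^{-2}+K^\theta\big(K^{-s/2}+K^{-\alpha/2}\big)\lesssim K^{-\theta}.
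\]
Thus $(u_N)$ is a Cauchy family in $\rho$-probability. We denote its limit by
$u(t)=\Phi_tu_0$. Letting $N'\to\infty$ and using time reversal, we obtain (i)
with $\gamma=\gamma_0/2$. Since $\sum_j\epsilon_{2^j}<\infty$, the
Borel--Cantelli lemma gives the almost everywhere convergence.

The map $\Phi_t^N$ preserves $\rho_N$, and $\rho_N\to\rho$ in total variation.
Hence $u(t)$ has law $\rho$. To pass to the limit in \eqref{eq:sol}, we write for
$M\le N$
\[
 F_N(u_N)-F(u)=(F_N-F_M)(u_N)+\big(F_M(u_N)-F_M(u)\big)+(F_M-F)(u).
\]
By Proposition~\ref{prop:Gibbs}, the $L^1(0,T;\dot H^{-2})$ norms of the first
and last terms have expectation $O(M^{-1/2})$ under $\rho_N$ and $\rho$,
respectively. For fixed $M$ the middle term tends to zero in probability, since
$F_M$ is continuous on $\dot H^{-1}$. Letting $N\to\infty$ and then $M\to\infty$,
we conclude that $u$ satisfies \eqref{eq:sol} at level $\infty$. In particular,
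it is $1$-admissible.

Let now $u$ be any process as in (iii). Since the law of $u(0)$ is at most
$B\rho$, the process $\Phi_tu(0)$ is also $B$-admissible of level $\infty$.
Proposition~\ref{prop:iterate}, applied to both processes, gives for fixed $t$
\[
 \Prob\big(\|\Pi_K(u(t)-\Phi_tu(0))\|>2K^{-2}\big)\lesssim K^{-1}.
\]
We let $K\to\infty$ and use the continuity of the paths to obtain (iii). The
group property follows by applying (iii), forward and backward in time, to the
process $t\mapsto\Phi_{t+t'}u_0$.
\end{proof}

As a consequence, the equilibrium time correlations of the Galerkin system have a
limit.

\begin{corollary}\label{cor:main}
Let $s>0$, $t_1,\dots,t_k\in[-T,T]$, and let $l_1,\dots,l_k$ be bounded real
linear functionals on $\dot H^{-s}$. With $\epsilon_N$ as in
Theorem~\ref{thm:main},
\[
 \Big|\int\prod_{j=1}^kl_j(\Phi^N_{t_j}u_0)\dd\rho_N
 -\int\prod_{j=1}^kl_j(\Phi_{t_j}u_0)\dd\rho\Big|\lesssim\epsilon_N^{1/2}.
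\]
\end{corollary}

\begin{proof}
By invariance the two products are bounded in $L^2(\rho_N)$ and $L^2(\rho)$,
respectively. Replacing both measures by $\min(\rho_N,\rho)$ therefore causes an
error $O(N^{-1/4})$. Under this measure, the exceptional set of
Theorem~\ref{thm:main}(i) contributes $O(\epsilon_N^{1/2})$ to the difference,
and its complement contributes $O(\epsilon_N)$.
\end{proof}

\section{Examples}\label{sec5}

We verify \eqref{as:G} for two classes of domains. In both cases the bound comes
from the classical theorems of Koebe.

\subsection{Simply connected domains}
We identify $\R^2$ with $\mathbf C$. Let $\Omega\ne\mathbf C$ be simply
connected, not necessarily bounded, and let $f$ map the unit disc conformally
onto $\Omega$ with $f(0)=x$. For $y=f(\zeta)$ we have
$G(x,y)=\frac1{2\pi}\log(1/|\zeta|)$. Koebe's theorems \cite[Chapter~1]{Po} state
that
\[
 |f'(0)|\le4d(x),\qquad|f(\zeta)-x|\le|f'(0)|\frac{|\zeta|}{(1-|\zeta|)^2}.
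\]
Thus either $|\zeta|\ge1/2$ or $|x-y|\le16d(x)|\zeta|$. In both cases
\begin{equation}\label{eq:Koebe}
 G(x,y)\le\frac1{2\pi}\log\Big(2+\frac{16d(x)}{|x-y|}\Big).
\end{equation}
Theorem~\ref{thm:main} therefore applies to every bounded simply connected
domain, for instance to the disc, to polygons, to slit domains and to the von
Koch snowflake.

\subsection{Multiply connected domains}
Let $\Omega$ be bounded, and assume that every connected component of
$\mathbf C\setminus\Omega$ has diameter at least $c>0$. This covers all bounded
Lipschitz domains, and all bounded finitely connected domains without isolated
boundary points. Given $x\in\Omega$, choose $\xi\in\partial\Omega$ with
$|x-\xi|=d(x)$. Let $\Sigma$ be the closure in the Riemann sphere of the
component of $\mathbf C\setminus\Omega$ that contains $\xi$, and choose a finite
point $\xi'\in\Sigma$ with $|\xi-\xi'|\ge c/3$. The component $\Omega'$ of the
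complement of $\Sigma$ that contains $\Omega$ is simply connected. The map
$m(z)=1/(z-\xi')$ sends $\Omega'$ onto a simply connected plane domain which
omits $m(\xi)$. For $y\in\Omega$,
\[
 \frac{|m(x)-m(\xi)|}{|m(x)-m(y)|}=\frac{|x-\xi|}{|x-y|}\,\frac{|y-\xi'|}{|\xi-\xi'|}
 \le\Big(1+\frac{3\operatorname{diam}\Omega}c\Big)\frac{d(x)}{|x-y|}.
\]
The Green function increases with the domain and is conformally invariant. Hence
\eqref{eq:Koebe}, applied to $m(\Omega')$, gives \eqref{as:G}.

\begin{thebibliography}{99}

\bibitem{AF} L.~Ambrosio and A.~Figalli, \emph{On flows associated to Sobolev
vector fields in Wiener spaces: an approach \`a la DiPerna--Lions}, J. Funct.
Anal. 256 (2009), 179--214.

\bibitem{AKoL} A.~Andersson, M.~Kov\'acs, and S.~Larsson, \emph{Weak error
analysis for semilinear stochastic Volterra equations with additive noise},
J. Math. Anal. Appl. 437 (2016), 1283--1304.

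\bibitem{AKrL} A.~Andersson, R.~Kruse, and S.~Larsson, \emph{Duality in refined
Sobolev--Malliavin spaces and weak approximation of SPDE}, Stoch. Partial Differ.
Equ. Anal. Comput. 4 (2016), 113--149.

\bibitem{Bo} J.~Bourgain, \emph{Invariant measures for the 2D-defocusing
nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996), 421--445.

\bibitem{BB} J.~Bourgain and A.~Bulut, \emph{Almost sure global well posedness
for the radial nonlinear Schr\"odinger equation on the unit ball I: the 2D case},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 1267--1288.

\bibitem{Br} B.~Bringmann, \emph{Almost sure local well-posedness for a
derivative nonlinear wave equation}, Int. Math. Res. Not. (2021), 8657--8697.

\bibitem{BCST} N.~Burq, N.~Camps, C.~Sun, and N.~Tzvetkov, \emph{Probabilistic
well-posedness for the nonlinear Schr\"odinger equation on the 2d sphere I:
positive regularities}, arXiv:2404.18229.

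\bibitem{BTT} N.~Burq, L.~Thomann, and N.~Tzvetkov, \emph{Remarks on the Gibbs
measures for nonlinear dispersive equations}, Ann. Fac. Sci. Toulouse Math. 27
(2018), 527--597.

\bibitem{CGT} J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite propagation
speed, kernel estimates for functions of the Laplace operator, and the geometry
of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem{CHK} A.~J. Chorin, O.~H. Hald, and R.~Kupferman, \emph{Optimal
prediction and the Mori--Zwanzig representation of irreversible processes}, Proc.
Natl. Acad. Sci. USA 97 (2000), 2968--2973.

\bibitem{Da} E.~B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge
University Press, 1989.

\bibitem{DNY} Y.~Deng, A.~R. Nahmod, and H.~Yue, \emph{Invariant Gibbs measures
and global strong solutions for nonlinear Schr\"odinger equations in dimension
two}, Ann. of Math. 200 (2024), 399--486.

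\bibitem{DNY2} Y.~Deng, A.~R. Nahmod, and H.~Yue, \emph{Random tensors,
propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228
(2022), 539--686.

\bibitem{FOSW} C.~Fan, Y.~Ou, G.~Staffilani, and H.~Wang, \emph{2D-defocusing
nonlinear Schr\"odinger equation with random data on irrational tori}, Stoch.
Partial Differ. Equ. Anal. Comput. 9 (2021), 142--206.

\bibitem{HP} U.~Haagerup and G.~Pisier, \emph{Bounded linear operators between
$C^*$-algebras}, Duke Math. J. 71 (1993), 889--925.

\bibitem{Ja} S.~Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University
Press, 1997.

\bibitem{NZZ} P.~T. Nam, R.~Zhu, and X.~Zhu, \emph{Dynamical classical-field
limit of Bosonic Gibbs states: Renormalized Hartree NLS correlations in 2D and
3D}, arXiv:2608.26477.

\bibitem{OT} T.~Oh and L.~Thomann, \emph{A pedestrian approach to the invariant
Gibbs measures for the 2-d defocusing nonlinear Schr\"odinger equations}, Stoch.
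Partial Differ. Equ. Anal. Comput. 6 (2018), 397--445.

\bibitem{Pi} G.~Pisier, \emph{Introduction to Operator Space Theory}, Cambridge
University Press, 2003.

\bibitem{Po} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps},
Springer, 1992.

\bibitem{Si} B.~Simon, \emph{The $P(\varphi)_2$ Euclidean (Quantum) Field
Theory}, Princeton University Press, 1974.

\bibitem{Tz} N.~Tzvetkov, \emph{Invariant measures for the defocusing nonlinear
Schr\"odinger equation}, Ann. Inst. Fourier 58 (2008), 2543--2604.

\bibitem{WYZZ} Y.~Wang, H.~Yue, C.~Zhang, and L.~Zhao, \emph{Invariant Gibbs
measures and global dynamics for fractional cubic Schr\"odinger equations on the
torus}, arXiv:2606.30223.

\bibitem{Yu} V.~I. Yudovich, \emph{Non-stationary flow of an ideal incompressible
liquid}, USSR Comput. Math. Math. Phys. 3 (1963), 1407--1456.

\end{thebibliography}

\end{document}
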